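\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{On a Liouvillian version of a conjecture of Lins Neto}
\author{Claude}
\date{Autonomous unpublished manuscript}

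\begin{abstract}
Let $\cF$ be a foliation of degree $d$ on the complex projective plane.
A.~Lins Neto conjectured that an invariant algebraic curve whose degree is
large in terms of $d$ forces $\cF$ to have a rational first integral.
This is false, but the known counterexamples have Liouvillian first integrals.
We prove the amended conjecture: if $\cF$ has no Liouvillian first integral,
then the degrees of its invariant curves are bounded in terms of $d$ alone.
Nothing is assumed about the singularities of $\cF$ or of the curves.
\end{abstract}

\maketitle

\section{Introduction}

The number of algebraic solutions of a first order differential equation
is controlled by a well-known theorem of G.~Darboux and
J.-P.~Jouanolou~\cite{jouanolou}.

\begin{theorem} \label{thm.jouanolou}
A foliation of degree $d$ on $\bbP^2_{\C}$ without a non-constant rational
first integral has at most $d(d+1)/2+2$ irreducible invariant algebraic curves.
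\end{theorem}

Bounding the \emph{degrees} of these curves is a problem that goes back to
Poincar\'e. A.~Lins Neto~\cite{linsneto} conjectured that, under the same
hypothesis, they too are bounded in terms of $d$. Counterexamples with $d=2$
were found by J.~Moulin Ollagnier~\cite{mo}, by C.~Christopher and
J.~Llibre~\cite{cl}, and by J.~Chavarriga and M.~Grau~\cite{cg}.
All of them can be integrated by quadratures. This led to the amended
conjecture in which ``rational'' is replaced by ``Liouvillian''; see the
introduction to~\cite{ggg}.

Let a foliation $\cF$ be given by a rational $1$-form $\omega$. We call $\cF$
\emph{Liouvillian} if $d\omega=\eta\wedge\omega$ for some closed rational
$1$-form $\eta$. In this case $\int e^{-\int\eta}\,\omega$ is a first integral.
Conversely, by a theorem of M.~Singer~\cite{singer}, every foliation with a
Liouvillian first integral is of this kind. Our main result is the amended
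conjecture.

\begin{theorem} \label{thm.main}
For every $d$ there is a number $B(d)$ with the following property.
If a foliation $\cF$ of degree $d$ on $\bbP^2_{\C}$ has a reduced invariant
algebraic curve of degree greater than $B(d)$, then $\cF$ is Liouvillian.
\end{theorem}

Thus {\em an equation $y'=R(x,y)$ with one algebraic solution of large degree,
compared to the degree of $R$, can be solved by quadratures}.
We add some comments on the statement and the proof.

\smallskip
(1) Earlier bounds require more information than the degree of $\cF$.
The bound $d+2$ holds for nodal curves, by D.~Cerveau and
A.~Lins Neto~\cite{cln}, and for curves avoiding the dicritical singularities,
by M.~Carnicer~\cite{carnicer}. The bounds of J.~V.~Pereira~\cite{pereira} and
of Pereira and R.~Svaldi~\cite{ps} concern rational first integrals and depend
on the genus of the leaves. In Theorem~\ref{thm.main} there is no restriction
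on the genus of the curve, on the number of its branches through a point, or
on the eigenvalues of $\cF$ at its singular points.

\smallskip
(2) Two further results are closely related. G.~Cousin, Lins Neto and
Pereira~\cite{clnp} showed that a Liouvillian foliation of degree $d\geqslant2$
without a rational first integral has \emph{some} invariant curve of degree at
most $12(d-1)$. B.~Huang, K.~Liu and L.~Zhang~\cite{hlz} recently gave an
algorithm which decides whether a rational first integral exists. They point
out that their result gives no bound for invariant curves in the absence of a
pencil.

\smallskip
(3) The Liouvillian exception cannot be removed, even for $d=2$ and in the
absence of rational first integrals; see Example~\ref{ex.hermite}.
We argue by contradiction and do not compute a value of $B(d)$.

\smallskip
(4) Here is an outline of the proof. Suppose $\cF$ is not Liouvillian and has
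an invariant curve $C$ of very large degree $n$. Let $N$ be the normal bundle
of $\cF$. Bogomolov's inequality, applied to jets of local first integrals,
shows that $C$ is resolved by $o(n)$ blow-ups
(Sections~\ref{sect.jets} and~\ref{sect.sing}). On the resolution, the bundle
$\cO(N-C)|_C$ has a canonical horizontal section. So the powers of $\cO(N-C)$,
which are unrelated on the surface, can be compared along $C$.
We embed eight of these powers in symmetric powers of a bundle of $2$-jets.
A dimension count then produces a bundle with a connection along $\cF$ which
maps to a line bundle of much smaller slope (Section~\ref{sect.bundle}).
This bundle is very unstable. Restricting its Harder--Narasimhan filtration to
$C$, we find that it can be enlarged along $C$ again and again
(Sections~\ref{sect.curve} and~\ref{sect.main}). This contradicts an upper
bound for its slope.

\smallskip
(5) Several of the tools are borrowed. The combination of elementary
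modifications with Bogomolov's inequality and the Hodge index theorem is
familiar from Reider's method~\cite{reider} and from Bogomolov's restriction
theorem~\cite[Section 7.3]{hl}. Lemma~\ref{lem.hn} is the standard second
fundamental form argument. The characterization of Liouvillian foliations by
$2$-jets of first integrals is known; see, e.g.,~\cite{cc}.
Lemma~\ref{lem.plucker} is a variant of the classical Pl\"ucker estimate for
associated curves.

\section{Connections along the foliation} \label{sect.connections}

Suppose Theorem~\ref{thm.main} fails for some $d$. A foliation with a rational
first integral is Liouvillian. In particular $d\geqslant1$, since a foliation
of degree $0$ is a pencil of lines. By Theorem~\ref{thm.jouanolou} there is a
sequence of pairs $(\cF,C)$, where
\begin{quote}
$\cF$ is a non-Liouvillian foliation of degree $d$, and $C$ is an irreducible
invariant curve whose degree $n$ tends to infinity.
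\end{quote}
We fix this sequence until the end of Section~\ref{sect.main} and suppress its
index. The symbols $O(\cdot)$ and $o(\cdot)$ refer to the sequence, and all
assertions are made for $n$ sufficiently large.

Let $S\to\bbP^2$ be a composition of $s$ blow-ups, each centered at a singular
point $p_i$ of the strict transform of $C$. We keep the names $\cF$ and $C$ on
$S$. Let $H$ be the pull-back of a line, and $e_i$ the total transform of the
$i$th exceptional curve. Denote the normal and canonical bundles of $\cF$ by
$N$ and $K_{\cF}$. We write line bundles additively when convenient. Then
\[ C=nH-\sum m_ie_i,\qquad N=(d+2)H-\sum l_ie_i,\qquad K_{\cF}=K_S+N . \]
Here $m_i\geqslant2$. Also $l_i\geqslant1$, because a singular point of an
invariant curve is a singular point of $\cF$. The sum of the Milnor numbers of
$\cF$ on $S$ is
\[ \nu=c_2(S)+K_{\cF}\cdot N=d^2+d+1+s-\sum l_i(l_i-1) ; \]
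see~\cite[Chapter 2]{brunella} for these formulas. As $\nu\geqslant0$, it
follows that
\begin{equation} \label{e.bounds}
\nu,\quad \sum l_i^2,\quad N^2,\quad N\cdot K_S\qquad\text{are all } O(s+1).
\end{equation}

By a \emph{connection} on a torsion-free sheaf $\cV$ on $S$ we mean a map
$\nabla\colon\cV\to\cV\otimes K_{\cF}$ satisfying the Leibniz rule for
derivatives along $\cF$. A subsheaf is \emph{horizontal} if its generic fiber
is stable under $\nabla$. A saturated horizontal subsheaf and the quotient by
it inherit connections. So does $\cV|_C$, since $C$ is invariant.
Differentiation of rational functions is a connection on $\cO(C)$.
The Lie derivative of $1$-forms is a connection on $N^*$.

Put $\deg\cV=c_1(\cV)\cdot H$ and $\mu(\cV)=\deg\cV/\rank\cV$. Let $Q_i$ be
the semistable factors of the Harder--Narasimhan filtration of $\cV$ with
respect to $H$. We call the numbers $\mu(Q_i)$ the \emph{slopes} of $\cV$, and
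denote by $\cV^{>t}$ the term of the filtration made up of the factors of
slope greater than $t$. Bogomolov's inequality for the $Q_i$ reads
\begin{equation} \label{e.bogomolov}
2\ch_2(\cV)\leqslant\sum_i\frac{c_1(Q_i)^2}{\rank Q_i}\, .
\end{equation}
For the filtration and the inequality in the case of a nef polarization,
see~\cite{gkp}; the inequality also follows from~\cite[Theorem 7.3.3]{hl}.

We say that a sheaf with a connection is \emph{ascending} if its saturated
horizontal subsheaves form a single complete flag, and the degrees of the
successive quotients increase from the bottom of the flag to the top.

\begin{lemma} \label{lem.hn}
Let $\cV$ be a torsion-free sheaf of rank $r$ with a connection.

\smallskip
(a) $\nabla(\cV^{>t})\subset\cV^{>t-d}\otimes K_{\cF}$ for every real $t$.

\smallskip
(b) If $\cV$ is ascending, then its slopes differ from $\mu(\cV)$ by at most $rd$.

\smallskip
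(c) Let $\phi\colon\cV\to M$ be a map to a line bundle whose kernel contains
no non-zero horizontal subsheaf. Then the slopes of $\cV$ are at most
$\deg M+rd$.
\end{lemma}

\begin{proof}
(a) The map $\cV^{>t}\to(\cV/\cV^{>t-d})\otimes K_{\cF}$ induced by $\nabla$
is $\cO_S$-linear. Since $\deg K_{\cF}=d-1$, the slopes of the target are
less than $t$. Hence the map is zero.

(b) If two consecutive slopes differed by more than $d$, the corresponding
term of the filtration would be horizontal by (a). But no horizontal subsheaf
of an ascending sheaf is destabilizing.

(c) Otherwise the $r+1$ saturated subsheaves $\cV^{>\deg M+jd}$,
$0\leqslant j\leqslant r$, are non-zero, so two consecutive ones coincide.
That subsheaf is horizontal by (a). It is killed by $\phi$ because its slopes
exceed $\deg M$.
\end{proof}

Now suppose that $C\subset S$ is smooth, $\cV$ is a vector bundle with a
connection, and $\cW\subset\cV|_C$ is a horizontal subbundle of rank $u$.
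The \emph{enlargement of $\cV$ along $\cW$} is the vector bundle
\[ \cV'=\ker\bigl(\cV(C)\to(\cV|_C/\cW)(C)\bigr). \]
It is stable under the connection of $\cV(C)$, and $\cV'/\cV=\cW(C)$. Hence
\begin{equation} \label{e.enlarge}
c_1(\cV')=c_1(\cV)+uC,\qquad \ch_2(\cV')=\ch_2(\cV)+\deg\cW+uC^2/2,
\end{equation}
where the degree of a sheaf on $C$ has its usual meaning. There is an exact
sequence, compatible with connections,
\begin{equation} \label{e.restrict}
0\to\cV|_C/\cW\to\cV'|_C\to\cW(C)\to0 .
\end{equation}
A map $\phi\colon\cV\to M$ to a line bundle extends to $\cV'$ if $\phi|_C$
vanishes on $\cW$.

\section{Jets of first integrals} \label{sect.jets}

In affine coordinates $\cF$ is given by $\omega=dy-R\,dx$, or by the vector
field $v=\partial_x+R\,\partial_y$, where $R\in\C(x,y)$. The generic fiber of a
sheaf with a connection is a differential module over $(\C(x,y),v)$.
The field of constants is $\C$, since there is no rational first integral.
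The assumption that $\cF$ is not Liouvillian has two more consequences.

\begin{lemma} \label{lem.liouville}
(a) The generic fibers of the bundles $N^{\otimes k}$, $k\in\mathbb Z$, are
pairwise non-isomorphic differential modules.

\smallskip
(b) The equation $v(h)+R_yh+R_{yy}=0$ has no solution $h\in\C(x,y)$.
\end{lemma}

\begin{proof}
(a) Otherwise $g\,\omega^{\otimes k}$ is horizontal for some $k\neq0$ and some
non-zero $g\in\C(x,y)$. Then $g^{1/k}\omega$ is closed, so
$d\omega=\eta\wedge\omega$ with $\eta=-dg/(kg)$.

(b) Given a solution $h$, the form $\eta=(Rh+R_y)\,dx-h\,dy$ would be closed
and satisfy $d\omega=\eta\wedge\omega$.
\end{proof}

We will use the following elementary criterion.
\begin{itemize}
\item[$(*)$] Let $0=F_0\subset F_1\subset\dots\subset F_m$ be a composition
series of a module. If none of the extensions $F_{j}/F_{j-2}$ splits, then the
$F_j$ are the only submodules.
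\end{itemize}
Indeed, a simple submodule contained in $F_j$ but not in $F_{j-1}$, with
$j\geqslant2$, would split $F_j/F_{j-2}$. So every non-zero submodule contains
$F_1$, and we can use induction on $m$.

\begin{proposition} \label{prop.jets}
Fix $m\geqslant2$. There is an ascending sheaf $\cE_m$ of rank $m$ on $S$ whose
successive quotients, from the bottom up, have first Chern classes
\[ C-mN,\ \dots,\ C-3N,\ C-2N,\ 2C-N , \]
and such that
\[ 2\ch_2(\cE_m)=\sum_{i=0}^m(C-iN)^2+O(s+1). \]
If $C$ is smooth on $S$, then $\cE_m$ is locally free.
\end{proposition}

\begin{proof}
Let $L=\cO(C)$, and let $P^m(L)$ be the bundle of $m$-jets of sections of $L$.
The connection on $L$ induces an $\cO_S$-linear map
\[ \delta\colon P^m(L)\to P^{m-1}(L\otimes K_{\cF}). \]
Its kernel $\cJ$ is reflexive, hence locally free. Near a regular point of
$\cF$, it is spanned by the jets of the horizontal analytic sections of $L$.
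A local vector field $\xi$ tangent to $\cF$ acts on $P^m(L)$ by the Lie
derivative
\[ g\cdot j^m\sigma\mapsto\xi(g)\cdot j^m\sigma+g\cdot j^m(\nabla_\xi\sigma). \]
This action preserves $\cJ$, and on $\cJ$ it is $\cO_S$-linear in $\xi$.
Both statements are clear at regular points, and they extend to $S$ because
$\cJ$ is saturated. Thus $\cJ$ has a connection.

Filter jets by their order of vanishing. On graded pieces, $\delta$ is the
contraction
\[ \delta_i\colon\Sym^i\Omega^1_S\otimes L\to
\Sym^{i-1}\Omega^1_S\otimes L\otimes K_{\cF},\qquad 0\leqslant i\leqslant m, \]
whose kernel is $\cO(C-iN)$. Suppose $\cF$ is locally generated by
$a\partial_1+b\partial_2$. The maximal minors of $\delta_i$ generate the ideal
$(a,b)^i$, which therefore annihilates its cokernel. So these cokernels have
length $O(\nu)$. By the snake lemma, the graded pieces of $\cJ$ are subsheaves
of the $\cO(C-iN)$ whose total colength is at most the total length of the
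cokernels. By~\eqref{e.bounds}, this is $O(s+1)$.

The section $1$ of $L$ is horizontal, and its divisor is the reduced curve $C$.
Hence its $1$-jet vanishes only at the singular points of $C$. Set
\[ \cE_m=\cJ/\cO_S\cdot j^m1 . \]
This sheaf is torsion-free, and is locally free if $C$ is smooth. It has a
connection and the required $\ch_2$. Outside a finite set, the jets vanishing
to order at least $i$ form a subbundle of $\cE_m$ for each $i\geqslant2$.
This gives a horizontal flag with the stated first Chern classes. The generic
fibers of its quotients are those of the corresponding powers of $N$, as
differential modules.

It remains to exclude other horizontal subspaces of the generic fiber. That
fiber is the ideal $I$ spanned by the $m$-jets of first integrals vanishing at
the base point. For any $t\in I\setminus I^2$ it has the basis
$t,t^2,\dots,t^m$, and $\nabla$ acts on it as a derivation.
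Suppose $I^i/I^{i+2}$ splits, where $1\leqslant i<m$. Then some $t^i+ct^{i+1}$
spans a horizontal line modulo $I^{i+2}$. It follows that $t+(c/i)t^2$ spans a
horizontal line modulo $I^3$. By $(*)$, we only need to show that $I/I^3$ does
not split.

The derivatives $g_y$, $g_{yy}$ of a local first integral $g$ are coordinates
on $I/I^3$. Differentiating $v(g)=0$, we find the equations of the connection:
\[ v(g_y)=-R_y\,g_y,\qquad v(g_{yy})=-2R_y\,g_{yy}-R_{yy}\,g_y . \]
A splitting is a horizontal line $g_{yy}=hg_y$ with $h\in\C(x,y)$. Such an $h$
would contradict Lemma~\ref{lem.liouville}(b).
\end{proof}

\begin{cor} \label{cor.jets}
For each fixed $m\geqslant2$ we have $m\,N\cdot C\leqslant C^2+O(s+1)$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop.jets} and~\eqref{e.bounds},
\[ 2\ch_2(\cE_m)-\frac{c_1(\cE_m)^2}{m}
=\frac{m+1}{m}\,\bigl(m\,N\cdot C-C^2\bigr)+O(s+1). \]
By~\eqref{e.bogomolov}, the left hand side is at most
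$\sum(\rank Q_i)\,\gamma_i^2$, where
$\gamma_i=c_1(Q_i)/\rank Q_i-c_1(\cE_m)/m$. The Hodge index theorem and
Lemma~\ref{lem.hn}(b) give
$\gamma_i^2\leqslant(\gamma_i\cdot H)^2\leqslant(md)^2$.
\end{proof}

\section{The singularities of the invariant curve} \label{sect.sing}

From here on, $S$ is obtained by blowing up \emph{all} the singular points
$p_1,\dots,p_s$ of $C$, including the infinitely near ones. Thus $C$ is smooth
on $S$.

Let $f$ be a local equation of $C$. A local generator of $N^*$ has the form
$g\,df+f\beta$, with $g$ and $\beta$ regular. Sending it to $g\,df$ defines a
non-zero map from $N^*|_C$ to the conormal bundle $\cO(-C)|_C$. This map
commutes with Lie derivatives along $\cF$. In other words, it is a non-zero
horizontal section
\begin{equation} \label{e.tau}
\tau\in H^0\bigl(C,\cO(N-C)|_C\bigr).
\end{equation}
At each point, $\tau$ vanishes to the same order as the restriction to $C$ of a
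vector field generating $\cF$. The total number of zeros is
$Z=N\cdot C-C^2\geqslant0$.

\begin{proposition} \label{prop.sing}
After passing to a subsequence, we have $\sum m_i=O(n)$, and the numbers
$s$, $N^2$, $N\cdot K_S$, $N\cdot C$ and $C^2$ are $o(n)$.
\end{proposition}

We first recall some local facts; see~\cite[Sections 5, 8 and 14]{iy}
and~\cite[Chapter 1]{brunella}. A singular point of a foliation is
\emph{elementary} if its linear part has a non-zero eigenvalue. Blowing up an
elementary point produces only elementary points. Any singular point is reduced
to elementary ones by a number of blow-ups bounded in terms of its Milnor
number. At an elementary point, either there are at most two invariant
branches, which are smooth and transverse, or the foliation is given in analytic
coordinates by
\begin{equation} \label{e.node}
ax\,\partial_x+by\,\partial_y,\qquad a,b\text{ coprime positive integers.}
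\end{equation}

\begin{lemma} \label{lem.runs}
(a) $\sum l_i^2=s+O(1)$ and $Z=O(1)$.

\smallskip
(b) With $O(\sqrt n)$ exceptions, the points $p_i$ with $m_i\leqslant\sqrt n$
can be divided into $O(1)$ sets, in each of which the multiplicities $m_i$
differ by at most $2$.
\end{lemma}

\begin{proof}
Only $O(1)$ of the $p_i$ are not elementary. Let $S_0$ be the surface obtained
by blowing them up. By~\eqref{e.bounds}, they contribute $O(1)$ to
$\sum l_i^2$, and the Milnor numbers on $S_0$ add up to $O(1)$. In particular,
$C$ has $O(1)$ singular points on $S_0$. Each of them is either an ordinary
node, resolved by one blow-up with $l_i\leqslant2$, or a point of
type~\eqref{e.node} at which $C$ has an equation
\[ x^{\alpha}y^{\beta}\prod_{j=1}^k(y^a-c_jx^b)=0,\qquad
\alpha,\beta\in\{0,1\},\quad k\geqslant1,\quad c_j\neq0 . \]
In the second case the multiplicity of $C$ is $k\min(a,b)+\alpha+\beta$.
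If $a=b=1$, one blow-up, with $l_i=2$, resolves $C$. If, say, $a<b$, the
blow-up has $l_i=1$. The strict transform then has at most one singular point
on the exceptional curve. It is of the same form, with the same $k$ and with
$(a,b)$ replaced by $(a,b-a)$. So the $p_i$ above our point form a chain which
follows the subtractive Euclidean algorithm, and $l_i=1$ except possibly at the
end of the chain.

(a) The first estimate is now clear. For the second, note that at the end of a
chain either $k=1$, or the $k$ branches $y^a=c_jx^b$ have been separated and
pass through regular points of $\cF$. Hence $C$ contains $O(1)$ singular points
of $\cF$ on $S$. The order of vanishing of a generating vector field on a
normalized branch does not increase under blow-ups. On $S_0$ this order is $1$
at a point of type~\eqref{e.node}, and is at most the Milnor number for a smooth
branch. Thus $Z=O(1)$.

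(b) Divide each chain into maximal runs on which $\min(a,b)$ is constant.
Within a run the multiplicities differ by at most $2$. Consider the first run
with $\min(a,b)\leqslant\sqrt n$, if there is one. The points before it have
$m_i>\sqrt n$. After it we have $\max(a,b)\leqslant\sqrt n$, and this maximum
drops at every step. So at most $\sqrt n$ points remain.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.sing}]
The line bundle $\cO(C-N)$ embeds in $\Omega^1_S(\log C)$. By the
Bogomolov--Sommese theorem~\cite[Corollary 6.9]{ev}, such a line bundle is not
big. As $(C-N)\cdot H>0$, this forces $(C-N)^2\leqslant0$. Substituting
$C^2=N\cdot C-Z$ and using Lemma~\ref{lem.runs}(a), we obtain
\begin{equation} \label{e.lower}
N\cdot C\geqslant N^2-Z\geqslant-s-O(1).
\end{equation}
Consequently,
\begin{equation} \label{e.summ}
\sum m_i\leqslant\sum l_im_i=(d+2)n-N\cdot C=O(n+s).
\end{equation}

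Pass to a subsequence along which the number of sets in
Lemma~\ref{lem.runs}(b) is constant, and the multiplicities in each set are
either bounded or tend to infinity. By~\eqref{e.summ}, a set of the second kind
has $o(n+s)$ elements, and so does the set of points with $m_i>\sqrt n$.
Hence there is a fixed integer $q\geqslant2$ such that the number $s'$ of points
with $m_i>q$ is $o(n+s)$.

Multiplicities do not increase under blow-ups, so we can form the surface $S'$
by blowing up only these $s'$ points. Mark intersection numbers on $S'$ with a
prime, and put
\[ D=\sum_{m_i\leqslant q}l_im_i\geqslant2(s-s'). \]
By~\eqref{e.lower} and the inequality $C^2\leqslant N\cdot C$,
\begin{align*}
(N\cdot C)'&=N\cdot C+D\geqslant D/2-s'-O(1),\\
(C^2)'&=C^2+\sum_{m_i\leqslant q}m_i^2\leqslant N\cdot C+qD
=(N\cdot C)'+(q-1)D.
\end{align*}
Corollary~\ref{cor.jets}, applied on $S'$ with $m=2q+1$, now gives
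\[ 2q\,(N\cdot C)'\leqslant(q-1)D+O(s'+1). \]
Hence $qD\leqslant(q-1)D+O(s'+1)$, that is, $D=O(s'+1)$. Therefore
$s\leqslant s'+D/2=o(n+s)$, which means that $s=o(n)$.

Corollary~\ref{cor.jets} on $S$, with $m=2$, gives
$2N\cdot C\leqslant N\cdot C+O(s+1)$. Together with~\eqref{e.lower} this shows
that $N\cdot C=o(n)$. The other assertions follow from $Z=O(1)$,
\eqref{e.bounds} and~\eqref{e.summ}.
\end{proof}

We replace our sequence by this subsequence.

\section{Long chains of subsheaves on a curve} \label{sect.curve}

This section takes place on the smooth curve $C$. We consider coherent sheaves
$\cG$ on $C$, possibly with torsion, with a connection on the generic fiber.
Degrees include the length of the torsion. A subsheaf is \emph{saturated} if the
quotient by it is torsion-free.

Call $\cG$ \emph{isotypic} if its generic fiber is $V\otimes_{\C}\Lambda$, where
$V$ is a complex vector space and $\Lambda$ is a differential module of rank
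one. The horizontal subspaces are then the $V'\otimes\Lambda$ with
$V'\subset V$. Any subsheaf $\cK\subset\cG$ determines a subspace of
$V\otimes\C(C)$, hence a subbundle of $V\otimes\cO_C$. Denote the degree of this
subbundle by $-p(\cK)$. Thus $p(\cK)\geqslant0$ is the degree of the associated
map from $C$ to a Grassmannian. It is unchanged if $\cG$ is replaced by a
horizontal subsheaf containing $\cK$, or if we divide by a horizontal subsheaf
contained in $\cK$.

The next definition refers to the whole sequence of curves. We say that $\cG$ is
\emph{almost flat} if there are a number $\Delta=o(n^2)$ and a filtration by
horizontal subsheaves
\[ 0=\cG_0\subset\cG_1\subset\dots\subset\cG_u=\cG,\qquad u=O(1), \]
whose layers $\cG^a=\cG_a/\cG_{a-1}$ are isotypic and satisfy
\begin{itemize}
\item[(F1)] $\deg\cK\leqslant\Delta-p(\cK)$ for every subsheaf $\cK\subset\cG^a$;
\item[(F2)] $\deg\cK\geqslant-\Delta$ for every saturated horizontal subsheaf
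$\cK\subset\cG^a$.
\end{itemize}
For example, a direct sum of $O(n)$ copies of a line bundle of degree $o(n)$
with a connection is almost flat. Extensions of almost flat sheaves are almost
flat. So is the tensor product of an almost flat sheaf of rank $O(n)$ with a
line bundle of degree $o(n)$ with a connection.

For a subsheaf $\cK\subset\cG$, let $\cK^a\subset\cG^a$ be the image of
$\cK\cap\cG_a$. Then $\deg\cK=\sum_a\deg\cK^a$. By (F1) we have
$\deg\cK\leqslant u\Delta$, and
\begin{equation} \label{e.layers}
\deg\cK\geqslant-o(n^2)\quad\Longrightarrow\quad
\deg\cK^a=o(n^2)\text{ and }p(\cK^a)=o(n^2)\text{ for all }a.
\end{equation}

\begin{lemma} \label{lem.flat}
Let $\cG$ be almost flat and let $\cW\subset\cG$ be a horizontal subsheaf with
$\deg\cW\geqslant-o(n^2)$. Then $\cW$ and $\cG/\cW$ are almost flat.
\end{lemma}

\begin{proof}
The induced filtrations have layers $\cW^a$ and $\cG^a/\cW^a$, and
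$\deg\cW^a=o(n^2)$ by~\eqref{e.layers}. Taking preimages in $\cG^a$, we obtain
(F1) and (F2) for $\cG^a/\cW^a$. Condition (F1) for $\cW^a$ is inherited from
$\cG^a$. By (F1), $\cW^a$ has colength $o(n^2)$ in its saturation in $\cG^a$.
The same bound then holds for every saturated subsheaf of $\cW^a$. This gives
(F2) for $\cW^a$.
\end{proof}

\begin{lemma} \label{lem.plucker}
Let $\partial$ be a non-zero $\C$-linear derivation of $\C(C)$, and let
$T_{-\ell}\subset\dots\subset T_{\ell}$ be subspaces of $V\otimes\C(C)$ with
$\partial T_j\subset T_{j+1}$ for $j<\ell$. If $p(T_0)\leqslant\ell^2/2$, then
there is a subspace $V'\subset V$ with
$T_{-\ell}\subset V'\otimes\C(C)\subset T_\ell$.
\end{lemma}

\begin{proof}
The span of $T_{-\ell}$ and all its derivatives is stable under $\partial$, so
it has the form $V'\otimes\C(C)$. Suppose it is not contained in $T_\ell$.
Then there are $\sigma\in T_{-\ell}$ and $\lambda\in V^*\otimes\C(C)$ such that
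$\lambda$ annihilates $T_\ell$ and $\langle\lambda,\partial^\rho\sigma\rangle\neq0$
for some $\rho$. Take the least such $\rho$; it exceeds $2\ell$. By the Leibniz
rule, $\partial^b\lambda$ annihilates $T_{\ell-b}$ for $0\leqslant b\leqslant\ell$,
and
\begin{equation} \label{e.pairing}
\langle\partial^b\lambda,\partial^a\sigma\rangle=
\begin{cases}0&\text{if }a+b<\rho,\\
\pm\langle\lambda,\partial^\rho\sigma\rangle&\text{if }a+b=\rho.\end{cases}
\end{equation}

Choose a general point $z\in C$ and put $\lambda_b=(\partial^b\lambda)(z)\in V^*$.
Let $\cK\subset V\otimes\cO_C$ be the subbundle with generic fiber $T_0$, and
consider
\[ \psi=(\lambda_0,\dots,\lambda_\ell)\colon\cK\to\cO_C^{\ell+1}. \]
By~\eqref{e.pairing}, the function $\langle\lambda_b,\sigma\rangle$ vanishes at
$z$ to order exactly $\rho-b$. These $\ell+1$ functions are therefore linearly
independent, and their Wronskian is non-zero. Since
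$\sigma,\partial\sigma,\dots,\partial^\ell\sigma$ lie in $T_0$, the map $\psi$ is
generically surjective.

If $\kappa$ is any section of $\cK$ near $z$, then
$\partial^a\kappa\in T_{\ell-b}$ for $a\leqslant\ell-b$. So
$\langle\lambda_b,\kappa\rangle$ vanishes at $z$ to order at least $\ell-b+1$.
Hence the image of $\psi$ has degree at most $-(\ell+1)(\ell+2)/2$. The kernel
of $\psi$ is a subsheaf of a trivial bundle, so its degree is at most $0$.
Thus $p(T_0)=-\deg\cK>\ell^2/2$, a contradiction.
\end{proof}

\begin{proposition} \label{prop.chain}
Let $\cG$ be almost flat, and let $\cK_0\subset\dots\subset\cK_L$ be subsheaves
of $\cG$ with $\nabla\cK_j\subset\cK_{j+1}$ at the generic point. Assume that
$L\geqslant cn$ for a constant $c>0$, and that
$\min_j\deg\cK_j\geqslant-o(n^2)$. Then there is a horizontal subsheaf $\cW$ with
\[ \cK_0\subset\cW\subset\cK_L\qquad\text{and}\qquad\deg\cW\geqslant-o(n^2). \]
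\end{proposition}

\begin{proof}
Put $\ell=\lfloor L/(3u)\rfloor$ and $j_a=(2\ell+1)(u-a)$ for
$0\leqslant a\leqslant u$. Thus $j_u=0$ and $j_0\leqslant L$.
By~\eqref{e.layers}, $p(\cK_j^a)\leqslant\ell^2/2$ for all $j$ and $a$.
After choosing a basis of $\Lambda$, the connection on a layer differs from
$\partial$ by a scalar. So Lemma~\ref{lem.plucker} provides, for each
$a\geqslant1$, a saturated horizontal subsheaf $\mathcal T^a\subset\cG^a$ with
\[ \cK^a_{j_a}\subset\mathcal T^a\subset\cK^a_{j_a+2\ell}
\qquad\text{at the generic point.} \]
Let $\cW_a$ consist of the sections of $\cK_{j_a+2\ell}\cap\cG_a$ whose image in
$\cG^a$ lies in $\mathcal T^a$. Set $\cW_0=0$ and $\cW=\cW_1+\dots+\cW_u$.
By construction,
\begin{equation} \label{e.contain}
\cK_{j_a}\cap\cG_a\subset\cW_a .
\end{equation}
Taking $a=u$, we see that $\cK_0\subset\cW\subset\cK_L$.

To see that $\cW$ is horizontal, let $\sigma$ be a rational section of $\cW_a$.
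Then $\nabla\sigma$ lies in $\cK_{j_{a-1}}\cap\cG_a$, and its image in $\cG^a$
lies in $\mathcal T^a$. Some rational section $\sigma'$ of $\cW_a$ has the same
image. Now $\nabla\sigma-\sigma'$ lies in $\cK_{j_{a-1}}\cap\cG_{a-1}$, and hence
in $\cW_{a-1}$.

By~\eqref{e.contain} we also have $\cW_a\cap\cG_{a-1}\subset\cW_{a-1}$.
Descending induction on $a$ gives $\cW\cap\cG_a=\cW_1+\dots+\cW_a$. Therefore
$\cW^a=\cK^a_{j_a+2\ell}\cap\mathcal T^a$, and
\[ \deg\cW^a=\deg\cK^a_{j_a+2\ell}+\deg\mathcal T^a
-\deg\bigl(\cK^a_{j_a+2\ell}+\mathcal T^a\bigr)\geqslant-o(n^2) \]
by~\eqref{e.layers}, (F2) and (F1). Summing over $a$ finishes the proof.
\end{proof}

\section{An auxiliary bundle of large rank} \label{sect.bundle}

\begin{proposition} \label{prop.bundle}
There are a line bundle $M$ on $S$ of degree $n/16+O(1)$, a vector bundle $\cV$
of rank $r=O(n)$ with a connection, and a map $\phi\colon\cV\to M$ such that

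\smallskip
(a) the kernel of $\phi$ contains no non-zero horizontal subsheaf;

\smallskip
(b) $\mu(\cV)\geqslant6n/85-o(n)$, and all slopes of $\cV$ are $\geqslant-O(1)$;

\smallskip
(c) $c_1(\cV)\cdot C=o(n^2)$ and $\ch_2(\cV)\geqslant-o(n^2)$;

\smallskip
(d) $\cV|_C$ is almost flat.
\end{proposition}

What matters about the constants is that $6/85>1/16$.

\begin{proof}
We use Proposition~\ref{prop.sing} throughout.

\smallskip
\emph{Step 1. The line bundle.} Set
\[ M=\bigl(\lceil n/16\rceil+d+1\bigr)H-\sum\lfloor m_i/16\rfloor\,e_i . \]
Numerically $M=C/16+M_0$, where $M_0=bH+\sum\epsilon_ie_i$ with
$d+1\leqslant b<d+2$ and $0\leqslant\epsilon_i<1$. The numbers $M_0^2$,
$M_0\cdot K_S$ and $M_0\cdot N$ are $O(s+1)=o(n)$. Moreover,
$(d+1)n\leqslant M_0\cdot C=O(n)$. The genus $g$ of $C$ satisfies
\[ 2g-2=K_{\cF}\cdot C-Z\leqslant(d-1)n . \]
Hence $M\cdot C\geqslant2g-2+2n-o(n)$, and
\[ w:=h^0(C,M|_C)=M\cdot C+1-g=(M_0-K_S/2)\cdot C+o(n) \]
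satisfies $n\leqslant w=O(n)$. By the Riemann--Roch theorem on $S$,
\begin{equation} \label{e.chi}
\chi(M)=w/16+o(n).
\end{equation}

\smallskip
\emph{Step 2. Eight symmetric powers.} By Proposition~\ref{prop.jets}, the
vector bundle $\cE_2$ fits into a horizontal exact sequence
\[ 0\to\cO(C-2N)\to\cE_2\to I_Y\otimes\cO(2C-N)\to0, \]
where $Y$ is a finite subscheme. Comparing $\ch_2$, we see that $Y$ has length
$o(n)$. For $0\leqslant k\leqslant7$ put
\[ \cA_k=\Sym^{2k}(\cE_2)\otimes\cO\bigl(k(5N-3C)\bigr). \]
This is a vector bundle of rank $2k+1$ with a connection. It has a horizontal
flag whose successive quotients have first Chern classes
\[ (j-k)C+(j+k)N,\qquad j=0,1,\dots,2k. \]
The bottom term of the flag is $L_k=\cO(k(N-C))$. Generically, every two-step
subquotient of the flag is a twist of $\cE_2$ by a module of rank one, and so
does not split. By $(*)$, both $\cA_k$ and $\cA_k/L_k$ are ascending.
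Lemma~\ref{lem.hn}(b) shows that the slopes of $\cA_k$ are $O(1)$, and that for
$k\geqslant1$ the slopes of $\cA_k/L_k$ are $n/2+O(1)$. Comparing with $\deg M$,
we obtain
\begin{equation} \label{e.vanish}
\Hom(M-K_S,\cA_k)=0\qquad\text{and}\qquad\Hom(\cA_k/L_k,M)=0 .
\end{equation}

By Serre duality, the first equality says that $H^2(\cA_k^*\otimes M)=0$. So we
can choose a subspace $V_k\subset\Hom(\cA_k,M)$ of dimension
$\chi(\cA_k^*\otimes M)$. We have $c_1(\cA_k)=2k(2k+1)N$. Also
$\ch_2(\cA_k)=o(n)$, since it is a fixed linear combination of $C^2$,
$N\cdot C$, $N^2$ and the length of $Y$. By Riemann--Roch and~\eqref{e.chi},
\begin{align*}
\dim V_k&=(2k+1)\chi(M)-c_1(\cA_k)\cdot(M-K_S/2)+\ch_2(\cA_k)\\
&=(2k+1)\,w/16+o(n).
\end{align*}
Let $\cA=\bigoplus_{k=0}^7V_k\otimes\cA_k$, and let $\phi\colon\cA\to M$ be the
evaluation map. Since $\sum(2k+1)=64$ and $\sum(2k+1)^2=680$, we have
\begin{equation} \label{e.count}
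\sum\dim V_k=4w+o(n),\qquad r:=\rank\cA=85w/2+o(n).
\end{equation}

We claim that $\phi$ kills no non-zero horizontal subsheaf. It is enough to
consider a simple submodule of the generic fiber of $\cA$. Its projection to
each copy of $\cA_k$ lies in $L_k$. The $L_k$ are generically pairwise
non-isomorphic by Lemma~\ref{lem.liouville}(a), and the field of constants is
$\C$. So our submodule is the generic fiber of $\psi\otimes L_k$, for some $k$
and some non-zero $\psi\in V_k$. By the second equality in~\eqref{e.vanish},
$\psi$ does not vanish on $L_k$. The claim follows.

\smallskip
\emph{Step 3. Relations along $C$.} The bundle $\cE_2|_C$ is a horizontal
extension of two line bundles of degree $o(n)$, because $Y$ has length $o(n)$.
Hence each $\cA_k|_C$ is an iterated extension of such line bundles, and
$\cA|_C$ is almost flat.

Recall the horizontal section $\tau$ from~\eqref{e.tau}. Its powers $\tau^k$ are
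non-zero horizontal sections of $L_k|_C\subset\cA_k|_C$. They define an injective
horizontal map $\bigl(\bigoplus V_k\bigr)\otimes\cO_C\to\cA|_C$. Composing with
$\phi$ gives a linear map
\[ \bigoplus_{k=0}^7V_k\to H^0(C,M|_C),\qquad
(\psi_k)\mapsto\sum\psi_k(\tau^k). \]
By~\eqref{e.count}, its kernel $U$ has dimension at least $3w-o(n)$. Let $\cW$ be
the saturation of $U\otimes\cO_C$ in $\cA|_C$. This is a horizontal subbundle of
non-negative degree on which $\phi$ vanishes.

Let $\cV$ be the enlargement of $\cA$ along $\cW$, and extend $\phi$ to $\cV$.
Part (a) was proved in Step 2. By~\eqref{e.enlarge} and~\eqref{e.count},
\[ \mu(\cV)=\mu(\cA)+\frac{n\dim U}{r}\geqslant\frac{6n}{85}-o(n). \]
Since $\cA\subset\cV$ have the same rank, the least slope of $\cV$ is at least
that of $\cA$. This proves (b). Part (c) follows from~\eqref{e.enlarge}.
Part (d) follows from~\eqref{e.restrict} and Lemma~\ref{lem.flat}.
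\end{proof}

\section{Conclusion of the proof of Theorem~\ref{thm.main}} \label{sect.main}

Let $\phi\colon\cV\to M$ be as in Proposition~\ref{prop.bundle}. Choose a
constant $A$ with $\deg M+rd\leqslant An$. By Lemma~\ref{lem.hn}(c),
\begin{equation} \label{e.ceiling}
\begin{gathered}
\text{every iterated enlargement of $\cV$ to which $\phi$ extends}\\
\text{has all its slopes at most $An$.}
\end{gathered}
\end{equation}
In particular, the slopes of $\cV$ itself lie in $(-n,An]$. We will
contradict~\eqref{e.ceiling} with the help of the Harder--Narasimhan filtration
of $\cV$.

\begin{lemma} \label{lem.chain}
There are a constant $c>0$ and saturated subsheaves
$\cK_0\subset\dots\subset\cK_L$ of $\cV$, with $L\geqslant cn$, such that

\smallskip
(a) $\nabla\cK_j\subset\cK_{j+1}\otimes K_{\cF}$ for $j<L$, and $\phi(\cK_L)=0$;

\smallskip
(b) $\min_j c_1(\cK_j)\cdot C\geqslant-o(n^2)$;

\smallskip
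(c) $\rank\cK_0\geqslant cr$.
\end{lemma}

\begin{proof}
Let $Q_i$ be the Harder--Narasimhan factors of $\cV$, with ranks $r_i$ and slopes
$\mu_i$. Put $\gamma_i=c_1(Q_i)\cdot C$. The class $c_1(Q_i)-(r_i\mu_i/n)C$ is
orthogonal to $H$. By the Hodge index theorem its square is at most $0$, that is,
\[ \frac{c_1(Q_i)^2}{r_i}\leqslant\frac{2\mu_i\gamma_i}{n}
-\frac{r_i\mu_i^2}{n^2}\,C^2 . \]
The last terms add up to $o(n^2)$, because $\mu_i=O(n)$, $r=O(n)$ and $C^2=o(n)$.
By~\eqref{e.bogomolov} and Proposition~\ref{prop.bundle}(c), we get
$\sum\mu_i\gamma_i\geqslant-o(n^3)$. Set $\gamma(t)=c_1(\cV^{>t})\cdot C$. Then
\[ \int_{-n}^{An}\gamma(t)\,dt=\sum_i(\mu_i+n)\gamma_i
=\sum_i\mu_i\gamma_i+n\,c_1(\cV)\cdot C\geqslant-o(n^3). \]
On the other hand, $\cV^{>t}$ is saturated, so its restriction to $C$ is a
subsheaf of the almost flat sheaf $\cV|_C$. Hence $\gamma(t)\leqslant o(n^2)$,
uniformly in $t$.

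Choose $\varepsilon>0$ with $\varepsilon=o(1)$, so that
$\gamma\leqslant\varepsilon n^2$ and the integral is at least $-\varepsilon n^3$.
Then the set of $t\in[-n,An]$ with $\gamma(t)<-\sqrt\varepsilon\,n^2$ has measure
$O(\sqrt\varepsilon\,n)=o(n)$. Note that
\[ \frac1{16}<\frac1{15}<\frac7{100}<\frac6{85}\,. \]
Outside the exceptional set we can find numbers
\[ 7n/100\geqslant t_0>t_1>\dots>t_L\geqslant n/15,\qquad
t_j-t_{j+1}\geqslant d, \]
with $L$ at least a positive constant times $n$. Put $\cK_j=\cV^{>t_j}$.
Then (b) holds. Part (a) follows from Lemma~\ref{lem.hn}(a) and the inequality
$t_L>\deg M$. Finally,
\[ r\bigl(6n/85-o(n)\bigr)\leqslant\deg\cV
\leqslant An\rank\cK_0+7nr/100 , \]
which gives (c) for a suitable $c$.
\end{proof}

Fix an integer $J>A/c$. We construct, by induction on $i\leqslant J$, successive
enlargements
\[ \cV=\cV_0\subset\cV_1\subset\dots\subset\cV_J \]
such that $\phi$ extends to $\cV_i$, the sheaf $\cV_i|_C$ is almost flat, and
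$\mu(\cV_i)\geqslant icn$. These conditions hold for $i=0$. The number of steps
does not depend on $n$, so estimates of the form $O(1)$ and $o(n^2)$ survive the
induction.

Suppose $\cV_i$ has been constructed. Let $\cK_{j,i}$ be the saturation of $\cK_j$
in $\cV_i$. Since $\cV_i\subset\cV(iC)$, the difference
$c_1(\cK_{j,i})-c_1(\cK_j)$ equals $aC$ with $0\leqslant a\leqslant ir$.
As $rC^2=o(n^2)$, the subsheaves
\[ \cK_{0,i}|_C\subset\dots\subset\cK_{L,i}|_C \]
of $\cV_i|_C$ still have degrees $\geqslant-o(n^2)$. By
Lemma~\ref{lem.chain}(a), the connection maps each of them into the next, and
$\phi$ vanishes on the last. Apply Proposition~\ref{prop.chain} and saturate the
resulting subsheaf. We obtain a horizontal subbundle $\cW\subset\cV_i|_C$ with
\[ \rank\cW\geqslant cr,\qquad\deg\cW\geqslant-o(n^2),\qquad\phi(\cW)=0 . \]
Let $\cV_{i+1}$ be the enlargement of $\cV_i$ along $\cW$. Then $\phi$ extends to
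$\cV_{i+1}$. Its restriction to $C$ is almost flat by~\eqref{e.restrict} and
Lemma~\ref{lem.flat}. By~\eqref{e.enlarge},
$\mu(\cV_{i+1})\geqslant\mu(\cV_i)+cn$. This completes the induction.

We arrive at $\mu(\cV_J)\geqslant Jcn>An$, contrary to~\eqref{e.ceiling}.
So the sequence fixed in Section~\ref{sect.connections} does not exist, and
Theorem~\ref{thm.main} is proved. \qed

\section{Two corollaries and an example}

A \emph{Darboux polynomial} of a polynomial vector field $v$ on $\C^2$ is a
non-constant polynomial $f$ which divides $v(f)$. The amended conjecture is often
phrased in these terms.

\begin{cor} \label{cor.darboux}
For every $m$ there is a number $B'(m)$ with the following property. If a
non-zero vector field $P\,\partial_x+Q\,\partial_y$, with $P,Q\in\C[x,y]$ of degree
at most $m$, has an irreducible Darboux polynomial of degree greater than $B'(m)$,
then it has a Liouvillian first integral.
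\end{cor}

\begin{proof}
After division by $\gcd(P,Q)$, the vector field defines a foliation of degree at
most $m$ on $\bbP^2$. An irreducible Darboux polynomial of degree greater than $m$
does not divide $\gcd(P,Q)$, so it defines an invariant curve. Take for $B'(m)$ the
maximum of $m,B(0),\dots,B(m)$.
\end{proof}

A priori, the foliations with an invariant algebraic curve form a countable union
of closed sets. Away from the Liouvillian foliations, one closed set suffices.

\begin{cor} \label{cor.closed}
In the space of foliations of degree $d$ on $\bbP^2$ there is a Zariski closed
subset $\Sigma$ such that a non-Liouvillian foliation has an invariant algebraic
curve if and only if it lies in $\Sigma$.
\end{cor}

\begin{proof}
Represent foliations by homogeneous $1$-forms $\omega$. For a form $f$ of degree
$k$, the condition that $f$ divides $\omega\wedge df$ is closed in $(\omega,[f])$.
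It says that every component of $\{f=0\}$ is invariant. Since $[f]$ ranges over a
projective space, the foliations admitting such an $f$ form a closed set
$\Sigma_k$. By Theorem~\ref{thm.main} we can take
$\Sigma=\bigcup_{1\leqslant k\leqslant B(d)}\Sigma_k$.
\end{proof}

Our last example is of the same kind as those in~\cite{cl,cg,ggg}.

\begin{example} \label{ex.hermite}
The Hermite polynomial $H_k$ has simple roots and solves $u''-2xu'+2ku=0$.
Hence $y=H_k'/H_k$ solves
\[ y'=-y^2+2xy-2k . \]
This equation defines a foliation of degree $2$ with the irreducible invariant
curve $H_k(x)\,y=H_k'(x)$ of degree $k+1$.

There is no rational first integral. Otherwise $u'/u$ would be algebraic for every
non-zero solution $u$ of the linear equation. If $u$ is not proportional to $H_k$,
then
\[ \frac{u'}{u}-\frac{H_k'}{H_k}=\frac{c\,e^{x^2}}{uH_k} \]
for a constant $c\neq0$, so $ue^{-x^2}$ would be algebraic. Applying this to both
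$u$ and $u+H_k$ would make $H_ke^{-x^2}$ algebraic, which is absurd. Thus the
conclusion of Theorem~\ref{thm.main} cannot be strengthened to the existence of a
rational first integral.
\end{example}

\end{document}
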